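\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newcommand{\OPT}{\ensuremath{\textsc{Opt}}}
\newcommand{\LEAD}{\ensuremath{\textsc{Lead}}}
\newcommand{\DC}{\ensuremath{\textsc{Dc}}}
\newcommand{\LDC}{\ensuremath{\textsc{Ldc}}}
\newcommand{\WFA}{\ensuremath{\textsc{Wfa}}}
\newcommand{\ALG}{\mathbb{A}}
\newcommand{\ALGB}{\mathbb{B}}
\newcommand{\E}{\operatorname{E}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{The Random Order Ratio of the $k$-Server Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the Random Order Ratio of the $k$-server problem is $(1+o(1))\ln k$. One deterministic algorithm attains this ratio on every metric space, bounded or not, with an additive term that depends only on $k$ and the spread of the initial configuration. The best bounds previously available were those for adversarial input: $k$ deterministically and $O(\log^2k)$ with randomization. The leading constant is new even for independent requests from a known distribution, where it was known only to lie between one and two. A polynomial-time version has ratio $O(\log k)$ and is instance optimal: on every multiset of requests in random order, it is within a constant factor of every online algorithm, including those that know the multiset. In contrast, Double Coverage, Lazy Double Coverage, and the Work Function Algorithm have Random Order Ratio $k$. Finally, a single algorithm is optimal up to constant factors under five different performance measures.
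\end{abstract}

\section{Introduction}

In the $k$-server problem~\cite{MMS90}, an online algorithm moves $k$ servers in a metric space so as to visit requests one at a time. Its worst case is now understood. The Work Function Algorithm (\WFA) has the optimal deterministic Competitive Ratio $k$~\cite{KP95,CKZ26}, and the randomized ratio is $\Theta(\log^2k)$~\cite{BCR23,OAI26}. These bounds do not say which algorithm to use when the order of the requests is not chosen by an adversary.

Boyar, Irani, and Larsen~\cite{BIL15} asked how the choice of algorithm depends on the performance measure, and answered the question for two servers on three collinear points. Some measures favor the greedy algorithm, and others favor Double Coverage (\DC)~\cite{CKPV91} and its lazy version (\LDC). As part of that study, they adapted Kenyon's Random Order Ratio~\cite{K96} to server problems. Here the adversary chooses the requests, but they arrive in a uniformly random order. They proved that the ratio is two for \DC{} and \LDC{} and unbounded for the greedy algorithm.

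For general $k$, the closest work concerns independent requests from a \emph{known} distribution on a finite metric space. Cogill and Lall~\cite{CL06} showed that making round trips from the centers of an optimal $k$-median solution is within a factor two of the best online policy. Kumar, Levin, Naor, and Panigrahi~\cite{KLNP26} and Christou~\cite{C26} recently proved that this policy is $O(\log k)$-competitive against the offline optimum. Christou's bound is $(2+o(1))\ln k$, and no policy with fixed centers does better~\cite{CL06,C26}. The lower bound for arbitrary policies is $H_k\approx\ln k$. A guarantee for random order implies the same guarantee for every distribution, known or unknown. To our knowledge, no bound better than the adversarial ones was known for random order on general metric spaces.

We determine the Random Order Ratio of the problem, including its leading constant. Our deterministic algorithm, \LEAD, has ratio $(1+o(1))\ln k$ on every metric space (Theorem~\ref{thm:ror}). It does not know the number of requests, and its guarantee involves neither the number of points nor the diameter. If the servers start at a common point, there is no additive term. Against an offline algorithm with $h\le k$ servers, the ratio is $\Theta(\log\frac{2k}{k-h+1})$. It is therefore constant for $k\ge1.01h$, whereas for adversarial input no number of extra servers gives a deterministic algorithm a constant ratio~\cite{BBCJ20}.

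We also compare online algorithms directly, as advocated in~\cite{BIL15}. A polynomial-time version of \LEAD{} is within a constant factor of every online algorithm on every multiset (Theorem~\ref{thm:direct}). The classical algorithms are far from this: \DC, \LDC, and \WFA{} gain nothing from random order (Theorem~\ref{thm:classical}). Nevertheless, one algorithm can be optimal up to constants under Competitive Analysis, the Max/Max Ratio, the Random Order Ratio, Average Analysis, and Relative Worst Order Analysis (Corollary~\ref{cor:all}).

The proof has two parts. The first is an online algorithm that learns where to station its servers. Recomputing a good solution at doubling times is a standard idea, but paying for relocation in every epoch would give an additive term that grows with the input. We show that total relocation cost can be charged to a telescoping sum. This part is in the spirit of Meyerson's analysis of facility location in random order~\cite{M01}.

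The second part turns an offline schedule into a static solution. It shares its outline with Christou's proof~\cite{C26}, which uses time-averaged server positions, occupancy radii, well-separated centers, and a trade-off between long request gaps and boundary crossings. The selection of centers goes back to $k$-median rounding~\cite{CGTS02}. We carry this out for sampling without replacement and remove the dependence on the size of the space. We also replace the final rounding step: instead of discarding surplus centers, we let pairs of centers share a server. This is what removes the factor two.

\section{Preliminaries}

\subsection{The Server Problem}

Let $(M,d)$ be any metric space, and let $S$ be the initial configuration of the $k$ servers. Fix a point $o\in S$, and write $|x|=d(o,x)$ and $\|X\|=\sum_{x\in X}|x|$. Thus $\|S\|=0$ if the servers start together.

The input is a multiset $R$ of $T$ requests, presented in a uniformly random order $r_1,\dots,r_T$. Requests at the same point are treated as distinct elements. Let $V$ be the finite set of points occurring in $R$ or $S$. For a function $g$ and a multiset $Q$, write $g(Q)=\sum_{r\in Q}g(r)$, and let $D(X,Q)=\sum_{r\in Q}d(r,X)$. We use two static costs:
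\[
F_k(Q)=\min_{X\subseteq V,\ 1\le|X|\le k}\bigl(\|X\|+D(X,Q)\bigr),\qquad
F_\infty(Q)=\min_{\emptyset\ne X\subseteq V}\bigl(\|X\|+D(X,Q)\bigr).
\]
By the triangle inequality, $|r|\le F_\infty(R)$ for every $r\in R$.

Every algorithm has a lazy version of no greater cost~\cite{MMS90}, which moves at most one server per request, and only to the requested point. $\OPT_h$ is the cost of an optimal lazy offline schedule for $h\le k$ servers starting at $h$ of the positions in $S$, and $\OPT=\OPT_k$.

Constants in $O(\cdot)$ are absolute, and those in $O_\eps(\cdot)$ depend only on $\eps$. We use the fact that the Chernoff--Hoeffding bounds hold for sampling without replacement~\cite{H63}.

\subsection{Server Algorithms}

In our algorithm, each server is responsible for at most two locations.

\begin{definition}
A \emph{station} is a triple $(x,x',q)$ with $x,x'\in M$ and $0\le q\le\frac12$. Its \emph{homes} are the \emph{anchor} $x$ and the point $x'$, and their \emph{surcharges} are
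\[
\beta(x)=q^2d(x,x'),\qquad\beta(x')=(1-q)^2d(x,x').
\]
The station is \emph{single} if $x=x'$. A \emph{plan} $P$ is a list of between $1$ and $k$ stations $(x_i,x_i',q_i)$. We define
\[
g_P(r)=\min_{\text{homes }y}\bigl(d(r,y)+\beta(y)\bigr),\qquad
\|P\|=\sum_i\bigl(|x_i|+d(x_i,x_i')\bigr).
\]
A request is \emph{assigned} to a home attaining the minimum, with ties broken in a fixed order.
\end{definition}

The function $g_P$ is nonnegative and $1$-Lipschitz. Since $q^2\le\frac14\le(1-q)^2$, a request $r$ assigned to either home of station $i$ satisfies
\begin{equation}\label{eq:anchor}
d(r,x_i)\le4g_P(r)\qquad\text{and}\qquad\beta(x_i)\le g_P(r).
\end{equation}

To \emph{execute} a plan with $k$ stations, server $i$ starts at $x_i$. When a request is assigned to one of its homes, it moves to that home if it is not already there, and makes a round trip to the request. At the end it returns to $x_i$.

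We measure relocation by $\delta(y,x)=d(y,x)+|x|-|y|$, which satisfies
\[
0\le\delta(y,x)\le2\min\{d(y,x),|x|\}.
\]
Given current anchors $Y=(y_1,\dots,y_k)$, the \emph{setup cost} of a plan with $k$ stations is
\[
\omega(Y,P)=\sum_i\bigl(\delta(y_i,x_i)+2d(x_i,x_i')\bigr).
\]

Let $t_j=\min\{2^j,T\}$ for $0\le j\le J=\lceil\log_2T\rceil$, and let $R_j$ consist of the first $t_j$ requests.

\begin{definition}
The algorithm \LEAD{} has parameters $0<\eps\le\frac1{10}$ and $1<\alpha\le704$. It serves $r_1$ using the plan $P_{-1}$ of single stations at $S$. After $2^j$ requests, if another request arrives, it chooses a plan $P_j$ with $k$ stations for which
\begin{equation}\label{eq:objective}
g_{P_j}(R_j)+\frac1\eps\,\omega(Y,P_j)
\end{equation}
is at most $\alpha$ times the infimum over all such plans, where $Y$ lists the anchors of $P_{j-1}$. It moves to the new anchors and executes $P_j$ on the requests up to number $2^{j+1}$.
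\end{definition}

Such a plan always exists. Indeed, if the infimum is zero, then anchors in a minimizing sequence approach all requested points. The infimum is then attained by moving those servers to single stations at these points and leaving the others in place.

Taking $\alpha=1+\eps$ gives our sharpest bound, with no claim about running time. The other end of the range is efficient.

\begin{proposition}\label{prop:poly}
For $\eps=\frac1{10}$ and $\alpha=704$, \LEAD{} can be implemented in deterministic polynomial time.
\end{proposition}
\begin{proof}
Consider any plan $P$. Replace each station that is assigned a request of $R_j$ by a single station at the assigned request nearest its anchor. Replace each other station $i$ by a single station at $y_i$. By~\eqref{eq:anchor}, the first term of~\eqref{eq:objective} becomes at most $8g_P(R_j)$, and $\omega$ grows by at most $8g_P(R_j)$. So the objective grows by a factor of at most $88$.

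Optimizing over plans of this restricted form is an instance of matroid median. The facilities are the pairs $(i,y)$ with $y\in R_j\cup\{y_i\}$, located at $y$ and with opening cost $\delta(y_i,y)/\eps$. At most one facility may be opened for each $i$, and a server with no open facility stays at $y_i$. Swamy~\cite{S16} gives a deterministic polynomial-time $8$-approximation for minimizing opening plus connection cost subject to a matroid constraint.
\end{proof}

\subsection{Quality Measures}

An algorithm $\ALG$ has \emph{Random Order Ratio} at most $c$ if there is a $b$, independent of $R$, such that for every $R$,
\[
\E[\ALG]\le c\,\E[\OPT]+b.
\]
As in~\cite{BIL15}, both costs are averaged over the order. As in~\cite{K96}, the ratio is asymptotic in the optimal cost. The definition in~\cite{BIL15} instead lets the length tend to infinity, and our upper bounds hold for that version when $\|S\|=0$. The ratio of the \emph{problem} is the best ratio achievable on all metric spaces.

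Independent, identically distributed requests are in uniformly random order once their multiset is fixed. Hence upper bounds for random order carry over to such requests, and lower bounds for such requests carry over to random order.

The remaining measures are recalled where they are used. Table~\ref{tab:results} summarizes the main bounds.

\begin{table}[t]
\centering
\begin{tabular}{|l|l|l|}\hline
Input and benchmark & Previous upper bound & This paper\\ \hline\hline
Random order, \OPT & $k$; $O(\log^2k)$ randomized & $(1+o(1))\ln k$\\ \hline
Known distribution, \OPT & $(2+o(1))\ln k$ & $(1+o(1))\ln k$\\ \hline
Random order, $\OPT_h$ & as in the first row & $O(\log\frac{2k}{k-h+1})$\\ \hline
Random order, best online & as in the first row & $O(1)$\\ \hline
\end{tabular}
\caption{Bounds for general metric spaces. All new bounds are deterministic and, in the form stated, best possible.}
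\label{tab:results}
\end{table}

\section{The Cost of Following the Leader}\label{sec:lead}

We show that \LEAD{} costs little more than the best plan in hindsight. Three lemmas are needed. The first bounds the cost of executing a plan, the second shows that past requests predict future ones, and the third shows that an optimal plan is cheap to set up.

\begin{lemma}\label{lem:execute}
The expected cost of executing $P$ on a multiset $Q$ in random order is at most $2g_P(Q)+2\sum_id(x_i,x_i')$.
\end{lemma}
\begin{proof}
The round trips cost twice the distances from the requests to their homes. Suppose $n$ requests are assigned to $x_i$ and $n'$ to $x_i'$, with $n+n'>0$. Among these, the expected number of maximal runs assigned to $x_i'$ is
\[
\frac{n'(n+1)}{n+n'}\le\frac{nn'}{n+n'}+1,
\]
and each run causes two moves between the homes. By the Cauchy--Schwarz inequality, $\frac{nn'}{n+n'}\le nq_i^2+n'(1-q_i)^2$. The right-hand side times $d(x_i,x_i')$ is the total surcharge of these requests.
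\end{proof}

The next bound holds for all Lipschitz functions simultaneously, and for the sum over all epochs. We state it for a slightly more general sequence of times.

\begin{lemma}\label{lem:sample}
Let $1\le t_0<\dots<t_J\le T$, where $t_{j+1}=(1+w_j)t_j$, $w_j=1$ for $j<J-1$, and $w_{J-1}\le1$. Let $R_j$ be the first $t_j$ requests, let $0<\eps\le1$, and define
\[
\mathrm{err}_j=\sup_g\bigl(g(R_{j+1}\setminus R_j)-(w_j+\eps)\,g(R_j)\bigr),
\]
where $g$ ranges over the nonnegative $1$-Lipschitz functions on $M$. Then $\sum_{j<J}\E[\mathrm{err}_j]=O_\eps(F_\infty(R))$.
\end{lemma}
\begin{proof}
For $Q\subseteq R$, put
\[
\xi_j(Q)=|Q\cap(R_{j+1}\setminus R_j)|-(w_j+\eps)|Q\cap R_j|.
\]
We first show that for every fixed $Q$,
\begin{equation}\label{eq:count}
\sum_j\E[\xi_j(Q)^+]=O_\eps(1).
\end{equation}
Let $m_j=|Q\cap R_j|$. Given $m_{j+1}=m$, the variable $m_j$ is hypergeometric with mean $m/(1+w_j)$. We have $\xi_j(Q)>0$ only if $m_j<m/(1+w_j+\eps)$, which is at least $\eps m/6$ below the mean. Hence
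\[
\E[\xi_j(Q)^+\mid m_{j+1}=m]\le me^{-\eps^2m/18}.
\]
Now reveal $R_J,R_{J-1},\dots$ in this order. The counts $m_j$ never increase, and after the first step a positive count decreases with probability at least $\frac12$ at each step. So each value $m\ge1$ occurs at most three times in expectation among $m_1,\dots,m_J$. The sum in~\eqref{eq:count} is therefore at most $3\sum_mme^{-\eps^2m/18}$.

Let $Z$ attain $F_\infty(R)$, and partition $R$ into sets $Q_z$ by nearest point of $Z$. Since $|\xi_j(\{r\})|\le2$, moving every request to its point of $Z$ shows that the expression defining $\mathrm{err}_j$ is at most
\[
2D(Z,R_{j+1})+\sum_{z\in Z}\xi_j(Q_z)\,g(z).
\]
Write $g(z)=(g(o)-|z|)^++g'(z)$. Since $g$ is nonnegative and $1$-Lipschitz, $0\le g'(z)\le2|z|$. With $Q^\rho=\bigcup_{|z|\le\rho}Q_z$, we have
\[
\sum_z\xi_j(Q_z)\,(g(o)-|z|)^+=\int_0^{g(o)}\xi_j(Q^\rho)\,d\rho.
\]
For $\rho\ge\|Z\|$, we have $Q^\rho=R$, and $\xi_j(R)<0$. Thus,
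\[
\mathrm{err}_j\le2D(Z,R_{j+1})+2\sum_z|z|\,\xi_j(Q_z)^++\int_0^{\|Z\|}\xi_j(Q^\rho)^+\,d\rho.
\]
The expectation of $D(Z,R_{j+1})$ is $\frac{t_{j+1}}TD(Z,R)$, and $\sum_jt_{j+1}\le3T$. Summing over $j$ and using~\eqref{eq:count} gives $6D(Z,R)+O_\eps(\|Z\|)$.
\end{proof}

Suppose that we charge a large price $\lambda$ for opening stations. Every station of an optimal plan then saves a great deal, so it is cheap to reach from any configuration that serves the requests reasonably well.

\begin{lemma}\label{lem:reach}
Let $\lambda>0$, and let $C$ minimize $\lambda\|C\|+g_C(Q)$ among plans with homes in $V$. For any anchors $Y=(y_1,\dots,y_k)$, there is a plan $P$ with $k$ stations such that $g_P\le g_C$ and
\[
\omega(Y,P)\le\frac{30}\lambda\bigl(g_C(Q)+D(Y,Q)\bigr).
\]
\end{lemma}
\begin{proof}
Let $Q_i$ be the requests of $Q$ assigned to station $i$ of $C$. Put $n_i=|Q_i|$, $e_i=d(x_i,Y)$, and $\Delta_i=g_C(Q_i)+D(Y,Q_i)$. By~\eqref{eq:anchor} and the triangle inequality,
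\[
n_ie_i\le4\Delta_i.
\]
Making station $i$ single increases $g_C(Q)$ by at most $3\Delta_i$, again by~\eqref{eq:anchor}. Optimality therefore gives $d(x_i,x_i')\le3\Delta_i/\lambda$.

Associate each station with a server of $Y$ nearest its anchor. Among the stations associated with the same server, call one minimizing $e_i+\beta(x_i)$ \emph{primary}, and give it that server. Give the other stations distinct unused servers. Any remaining servers become single stations where they are, at no setup cost. It suffices to show that the value of $\delta$ for station $i$ is at most $24\Delta_i/\lambda$. There are three cases.

\emph{Station $i$ is not primary.} Let $l$ be the primary station associated with the same server. For $r\in Q_i$,
\[
d(r,x_l)+\beta(x_l)\le d(r,x_i)+e_i+e_l+\beta(x_l)\le d(r,x_i)+2e_i+\beta(x_i)\le5g_C(r)+2e_i.
\]
So deleting station $i$ increases $g_C(Q)$ by at most $4\Delta_i+2n_ie_i\le12\Delta_i$. By optimality, $\lambda|x_i|\le12\Delta_i$, and hence $\delta\le2|x_i|\le24\Delta_i/\lambda$.

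\emph{Station $i$ is primary and $n_i\ge\lambda/2$.} Then $\delta\le2e_i\le16\Delta_i/\lambda$.

\emph{Station $i$ is primary and $n_i<\lambda/2$.} Replacing it by a single station at $o$ increases $g_C(Q)$ by at most $3\Delta_i+n_i|x_i|$ and saves at least $\lambda|x_i|$. So $\lambda|x_i|\le6\Delta_i$, and $\delta\le12\Delta_i/\lambda$.
\end{proof}

We can now bound the cost of the algorithm.

\begin{theorem}\label{thm:lead}
For every $R$ and every plan $C$ with homes in $V$,
\[
\E[\LEAD]\le2\alpha(1+O(\eps))\,g_C(R)+O_\eps\bigl(\|C\|+F_\infty(R)\bigr)+\|S\|.
\]
\end{theorem}
\begin{proof}
Let $\lambda=720\alpha/\eps^2$. For $0\le j<J$, let $C_j$ minimize $\lambda\|C_j\|+g_{C_j}(R_j)$ among plans with homes in $V$, chosen as a function of the multiset $R_j$. These plans are used only in the analysis. Let $f_j$ be the expected minimum, let $b_j$ be the expected setup cost of $P_j$, and put
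\[
a_j=\E[g_{P_j}(R_j)],\qquad c_j=\E[g_{C_j}(R_j)],\qquad u_j=\E[g_{P_{j-1}}(R_j)].
\]
Let $a,b,c,u$ be the corresponding sums over $0\le j<J$. Define $w_j$ and $\mathrm{err}_j$ as in Lemma~\ref{lem:sample}, and let
\[
\Phi=F_\infty(R)+\sum_j\E[\mathrm{err}_j]=O_\eps(F_\infty(R)).
\]

\emph{The optimal plans.} Given $R_j$, the set $R_{j-1}$ is a uniformly random half of it. Using $C_j$ for $R_{j-1}$ gives $f_{j-1}\le f_j-c_j/2$. Also, $c_0\le f_0$. Telescoping yields
\[
c_0+\dots+c_j\le2f_j,\qquad\text{where}\qquad f_j\le\lambda\|C\|+\frac{t_j}T\,g_C(R).
\]
In particular, $c\le2\lambda\|C\|+2g_C(R)$.

For a sharper bound, let $L=\lceil\log_2(1/\eps)\rceil$. For the last $L$ indices, use $c_j\le f_j$ together with $\sum_jw_jt_j<T$. For the earlier indices, use the telescoped bound, noting that $t_j\le\eps T$ there. This gives
\begin{equation}\label{eq:leaders}
\sum_jw_jc_j\le(1+2\eps)\,g_C(R)+(L+2)\lambda\|C\|.
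\end{equation}

\emph{The chosen plans.} If $Y$ lists the anchors of $P_{j-1}$, then $D(Y,R_j)\le4g_{P_{j-1}}(R_j)$ by~\eqref{eq:anchor}. Lemma~\ref{lem:reach} and the choice of $P_j$ imply
\begin{equation}\label{eq:step}
a_j+\frac{b_j}\eps\le\alpha\Bigl(c_j+\frac{120}{\eps\lambda}(c_j+u_j)\Bigr)=\alpha c_j+\frac\eps6(c_j+u_j).
\end{equation}
We have $u_0\le F_\infty(R)$ and $u_{j+1}\le3a_j+\E[\mathrm{err}_j]$, so $u\le3a+\Phi$. Summing~\eqref{eq:step} and absorbing the resulting term $\eps a/2$ into the left-hand side gives
\begin{equation}\label{eq:sums}
a+\frac b\eps\le2\alpha c+2\Phi,\qquad u\le6\alpha c+7\Phi.
\end{equation}

\emph{The total cost.} The first request costs at most $2F_\infty(R)$. The terms $|x|-|y|$ in $\delta$ telescope, so the total distance between successive anchors is at most $\|S\|$ plus the sum of the values of $\delta$. Given the first $t_j$ requests and the set $R_{j+1}\setminus R_j$, the order of this set is uniform, so Lemma~\ref{lem:execute} applies to every epoch. Thus,
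\begin{align*}
\E[\LEAD]&\le\|S\|+2F_\infty(R)+b+2\sum_j\E[g_{P_j}(R_{j+1}\setminus R_j)]\\
&\le\|S\|+b+2\sum_j(w_j+\eps)a_j+2\Phi\\
&\le\|S\|+2\alpha\sum_jw_jc_j+O(\eps\alpha c)+O(\Phi),
\end{align*}
where the last line uses~\eqref{eq:step} and~\eqref{eq:sums}. Now apply~\eqref{eq:leaders} and the bound on $c$.
\end{proof}

\section{The Random Order Ratio}\label{sec:ror}

It remains to find a plan that is cheap compared to the offline optimum. Fix $0<\eps\le\frac1{10}$ and $h\le k$, and put
\[
s=k-h+1,\qquad W=\E[\OPT_h]+\|S\|.
\]
Let $X_t$ be the configuration of the offline schedule after request $t$. Define a measure of total mass $h$ on $V$ by
\[
\mu(U)=\E\Bigl[\frac1T\sum_{t=1}^T\#\{\text{servers of }X_t\text{ in }U\}\Bigr].
\]
Since $\|X_t\|\le\|S\|+\OPT_h$, we have $\int|x|\,d\mu\le W$.

Write $B(p,\rho)$ for a closed ball and $B^\circ(p,\rho)$ for an open ball. The \emph{occupancy radius} of $p$ is
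\[
\tau(p)=\min\{\rho\ge0:\mu(B(p,\rho))\ge1-\eps\}.
\]
The function $\tau$ is $1$-Lipschitz, and $\mu(B^\circ(p,\tau(p)))<1-\eps$. Neither $\mu$ nor $\tau$ is random.

A server that moves little cannot be near a request much more often than it is near that point at a random time. The first lemma makes this precise.

\begin{lemma}\label{lem:radii}
$\tau(R)=O_\eps(W)$.
\end{lemma}
\begin{proof}
Let $\zeta=\eps/8$ and $\eta=\eps/4$. For $q\in R$, let $B_q=B(q,\zeta\tau(q))$, and let $p_q$ be the fraction of $R$ lying in $B_q$. For $r\in B_q$,
\[
(1-\zeta)\tau(q)\le\tau(r)\le(1+\zeta)\tau(q).
\]

Designate a serving server for each request, and cut the history of each server into \emph{segments}. Its first segment starts at the first request it serves. A segment starting at request $q$ lasts until that server serves a request outside $B_q$, which starts its next segment. Let $\ell_q$ be the number of configurations $X_t$ in the segment. Below, $\sum_q'$ ranges over the requests that start segments.

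Each segment other than a server's last one forces movement at least $\zeta\tau(q)$. For the last segments, use $\tau(q)\le|q|+\tau(o)$. Their starting points are visited by distinct servers, so their values $|q|$ sum to at most $\|S\|+\OPT_h$. Moreover, the mass outside $B^\circ(o,\tau(o))$ is at least $h-1+\eps\ge\eps h$, so $h\tau(o)\le W/\eps$. Consequently,
\begin{equation}\label{eq:starts}
\E\Bigl[{\sum_q}'\tau(q)\Bigr]=O_\eps(W).
\end{equation}

For any $q\in R$, let $N_q$ be the largest $m\ge0$ such that at least $m$ of the $\lfloor m/((1+\eta)p_q)\rfloor$ requests following $q$ lie in $B_q$. If fewer requests follow $q$, we use all of them. Given the position of $q$, the following requests are sampled without replacement from $R\setminus\{q\}$, of which a fraction at most $p_q$ lies in $B_q$. So the Chernoff bound gives $\Pr[N_q=m]\le e^{-\eta^2m/4}$. Choose $\kappa=O_\eps(1)$ such that
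\[
(1+\zeta)\E[(N_q-\kappa)^+]\le\eps/6\qquad\text{for all }q.
\]
By the definition of $N_q$, a segment starting at $q$ serves at most $1+N_q+(1+\eta)p_q\ell_q$ requests. Therefore,
\begin{equation}\label{eq:segments}
\tau(R)\le(1+\zeta){\sum_q}'\tau(q)\bigl(1+\kappa+(N_q-\kappa)^++(1+\eta)p_q\ell_q\bigr).
\end{equation}
In expectation, the terms $1+\kappa$ contribute $O_\eps(W)$ by~\eqref{eq:starts}. The terms $(N_q-\kappa)^+$ contribute at most $\frac\eps6\tau(R)$, as we see by extending the sum to all $q\in R$.

For the last terms, suppose $\tau(q)>0$ and $r\in B_q$. Throughout the segment, its server is within distance $2\zeta\tau(q)<\tau(r)$ of $r$. Simultaneous segments belong to different servers, so
\[
\E\Bigl[{\sum_q}'\tau(q)p_q\ell_q\Bigr]\le\sum_{r\in R}\frac{\tau(r)}{1-\zeta}\,\mu(B^\circ(r,\tau(r)))\le\frac{1-\eps}{1-\zeta}\,\tau(R).
\]
Since $(1+\zeta)(1+\eta)(1-\eps)/(1-\zeta)\le1-\eps/3$, taking expectations in~\eqref{eq:segments} gives $\tau(R)\le O_\eps(W)+(1-\eps/6)\,\tau(R)$.
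\end{proof}

The radii lead to a set of slightly more than $k$ centers. We pair up the surplus greedily. The cost of the last pair then determines disjoint balls around the unpaired centers. The offline schedule must leave some of these balls empty, and it can rarely do so for long.

\begin{lemma}\label{lem:plan}
There is a plan $C$ with homes in $V$ such that $\|C\|+F_\infty(R)=O_\eps(W)$ and
\[
2g_C(R)\le(1+O(\eps))\ln\frac ks\cdot\E[\OPT_h]+O_\eps(W).
\]
\end{lemma}
\begin{proof}
\emph{Centers.} Scan the requests in nondecreasing order of $\tau$. If an existing center $z$ satisfies $d(r,z)\le\tau(r)/\eps$, attach $r$ to it and write $z(r)=z$. Otherwise, make $r$ a center and attach it to itself. Let $Z$ be the set of centers. By Lemma~\ref{lem:radii},
\[
G:=\sum_rd(r,z(r))=O_\eps(W).
\]
Distinct centers satisfy $\eps\,d(z,z')>\max\{\tau(z),\tau(z')\}$. So the balls $B(z,\tau(z))$ are disjoint, and each has mass at least $1-\eps$. It follows that $|Z|\le2k$ and
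\[
\|Z\|\le2\int|x|\,d\mu+\tau(R)=O_\eps(W).
\]
In particular, $F_\infty(R)\le\|Z\|+G=O_\eps(W)$. If $|Z|\le k$, single stations at $Z$ prove the lemma. Assume from now on that $m=|Z|-k\ge1$.

\emph{The plan.} Let $N_z\ge1$ be the number of requests attached to $z$, and define
\[
c(z,z')=\frac{2N_zN_{z'}}{N_z+N_{z'}}\,d(z,z').
\]
Choose $m$ disjoint pairs of centers greedily, each time taking an available pair of least cost $c$. This is possible because $2m\le|Z|$. Let $\Lambda$ be the cost of the last pair.

A pair with $N_z\ge N_{z'}$ becomes the station $(z,z',N_{z'}/(N_z+N_{z'}))$, and each unpaired center becomes a single station. This gives a plan $C$ with $k$ stations and $\|C\|\le2\|Z\|$. The surcharges of the requests attached to a pair sum to $c(z,z')/2$. Thus,
\begin{equation}\label{eq:plancost}
2g_C(R)\le2G+m\Lambda.
\end{equation}

\emph{Disjoint balls.} Let $\nu_z$ be the distance from $z$ to the nearest other center. Then $\tau(z)\le\eps\nu_z$. Connecting each center to the other center nearest $o$ shows that $\sum_z\nu_z\le4\|Z\|$.

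For unpaired $z$, put $\rho_z=\Lambda/(2N_z)$. Two unpaired centers satisfy $c(z,z')\ge\Lambda$, which is equivalent to
\begin{equation}\label{eq:packing}
\rho_z+\rho_{z'}\le d(z,z').
\end{equation}
Call $z$ \emph{good} if it is unpaired and $\rho_z\le\nu_z$. If an unpaired $z$ is not good, then $B^\circ(z,\rho_z)$ contains another center, which is paired by~\eqref{eq:packing}. These open balls are disjoint, so there are at most $2m$ such $z$. Hence at most $4m$ centers are not good.

Define $U_z=B(z,\theta_z)$, where
\[
\theta_z=\begin{cases}\eps\nu_z+(1-3\eps)\rho_z&\text{if $z$ is good,}\\ \eps\nu_z&\text{otherwise.}\end{cases}
\]
For any two centers, $\theta_z+\theta_{z'}\le(1-\eps)\,d(z,z')$. This follows from~\eqref{eq:packing} if both are good, and from $\rho_z\le\nu_z$ if only $z$ is good. So the balls $U_z$ are disjoint, and each has mass at least $1-\eps$. Since the total mass is $h$,
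\[
\sum_{z\text{ good}}(1-\mu(U_z))\ge|Z|-h-4\eps m.
\]
Set $K=\ln\frac{2k}{\eps s}$ and $v_z=(1-\mu(U_z)-e^{-K})^+$. We have $|Z|e^{-K}\le\eps s\le\eps(|Z|-h)$ and $|Z|-h\ge m$. Therefore,
\begin{equation}\label{eq:deficit}
\sum_{z\text{ good}}v_z\ge(1-5\eps)m.
\end{equation}

\emph{Gaps.} Fix a good $z$. Let $Q_z$ consist of the requests attached to $z$ within distance $\eps\nu_z$ of it, and let $n_z=|Q_z|\ge1$. These requests divide the other positions of the sequence into $n_z+1$ possibly empty \emph{gaps}, whose lengths have the same distribution. Such a length $\ell$ satisfies $\Pr[\ell\ge i]\le(1-n_z/T)^i$, and hence $\Pr[n_z\ell/T>x]\le e^{-x}$. Thus,
\[
\E[n_z\ell/T]\le1,\qquad\E[(n_z\ell/T-K)^+]\le e^{-K}.
\]
Call a time $t$ \emph{vacant} if $X_t$ has no server in $U_z$. The expected fraction of vacant times is at least $1-\mu(U_z)$, and every vacant time lies in a gap. Let $I_z$ be the number of gaps, other than the first and the last, that contain a vacant time. Bounding the two end gaps separately, we obtain
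\[
n_z(1-\mu(U_z))\le2+K\E[I_z]+n_ze^{-K},
\]
and hence
\begin{equation}\label{eq:gaps}
n_zv_z\le2+K\E[I_z].
\end{equation}

\emph{Crossings.} Let $\varphi_z(x)=(\theta_z-d(x,z))^+$, and consider $\max_{x\in X_t}\varphi_z(x)$ as a function of $t$. It is at least $(1-3\eps)\rho_z$ after a request of $Q_z$, and it is zero at a vacant time. So its total variation is at least $2(1-3\eps)\rho_zI_z$.

On the other hand, $\sum_z|\varphi_z(x)-\varphi_z(x')|\le d(x,x')$ for all $x,x'$. This is clear if only one term is nonzero. If $x\in U_z$ and $x'\in U_{z'}$ with $z\ne z'$, it follows from $\theta_z+\theta_{z'}\le d(z,z')$. Therefore,
\begin{equation}\label{eq:cross}
\sum_{z\text{ good}}2\rho_zI_z\le\frac{\OPT_h}{1-3\eps}.
\end{equation}

\emph{Conclusion.} For good $z$, we have $\Lambda=2N_z\rho_z$, $v_z\le1$, and $\rho_z\le\nu_z$. So~\eqref{eq:gaps} gives
\[
\Lambda v_z\le2\rho_zn_zv_z+2(N_z-n_z)\nu_z\le2K\rho_z\E[I_z]+4\nu_z+2(N_z-n_z)\nu_z.
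\]
A request attached to $z$ but not in $Q_z$ is farther than $\eps\nu_z$ from $z$, so $\sum_z(N_z-n_z)\nu_z\le G/\eps$. Summing over good $z$ and using~\eqref{eq:deficit} and~\eqref{eq:cross}, we get
\[
(1-5\eps)\,m\Lambda\le\frac K{1-3\eps}\E[\OPT_h]+16\|Z\|+\frac{2G}\eps.
\]
Since $K=\ln(k/s)+O_\eps(1)$, the lemma follows from~\eqref{eq:plancost}.
\end{proof}

The matching lower bound is the familiar one from paging.

\begin{proposition}\label{prop:lower}
On $k+s$ points at pairwise distance one, every online algorithm, randomized or not, has Random Order Ratio at least $\frac s{2s-1}(H_{k+s}-H_{2s-1})$ against $\OPT_h$.
\end{proposition}
\begin{proof}
Let $n=k+s$, and use independent uniform requests. An online algorithm pays at least $s/n$ per request in expectation. End a phase as soon as $h$ distinct points have been requested in it. A phase has expected length $n(H_n-H_{n-h})$, and an offline algorithm can cover its points at cost at most $n-h=2s-1$. The claim follows as the number of requests tends to infinity.
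\end{proof}

Combining these results gives the main theorem.

\begin{theorem}\label{thm:ror}
For every metric space, initial configuration $S$, multiset $R$, and $h\le k$,
\[
\E[\LEAD]\le\Bigl(\alpha(1+O(\eps))\ln\frac k{k-h+1}+O_\eps(1)\Bigr)\E[\OPT_h]+O_\eps(\|S\|).
\]
The Random Order Ratio of the $k$-server problem is $(1+o(1))\ln k$, for both deterministic and randomized algorithms, and so is the ratio for independent requests from a known or unknown distribution. Against $\OPT_h$, the ratio is $\Theta(\log\frac{2k}{k-h+1})$, and this order is attained in polynomial time.
\end{theorem}
\begin{proof}
For the inequality, apply Theorem~\ref{thm:lead} to the plan of Lemma~\ref{lem:plan}.

For $h=k$, take $\alpha=1+\eps$, and let $\eps$ tend to zero so slowly with $k$ that the term $O_\eps(1)$ is $o(\log k)$. Proposition~\ref{prop:lower} gives the lower bound $H_{k+1}-1$, and its proof uses a known distribution.

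For general $h$, the upper bound follows from Proposition~\ref{prop:poly}. The lower bound is Proposition~\ref{prop:lower} when $s\le k/2$. When $s>k/2$, a constant suffices, and distinct requests in an infinite uniform space force ratio one.
\end{proof}

The classical algorithms do not share this improvement. Recall that on the line, \DC{} moves the servers adjacent to the request towards it at equal speed until one arrives. \LDC{} simulates these as \emph{virtual} servers and moves a real server only when the request is uncovered. It then moves the one whose virtual server has arrived, choosing the nearest if there is a tie. \WFA{} moves the server minimizing the distance moved plus the optimal cost of serving all requests so far and ending in the resulting configuration. We break its ties in the same way.

The next theorem extends the value two obtained for \DC{} and \LDC{} in~\cite{BIL15}. Since all three algorithms are $k$-competitive~\cite{CKPV91,CKZ26}, it is tight.

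\begin{theorem}\label{thm:classical}
For every $k$ and $\gamma>0$, there are $k+1$ collinear points on which \DC, \LDC, and \WFA{} have Random Order Ratio at least $k-\gamma$.
\end{theorem}
\begin{proof}
Take points $p_0<\dots<p_k$ with $d_i=p_i-p_{i-1}=L^{i-1}$, for a large integer $L$. Start with $p_k$ uncovered. The index of the uncovered point is called the \emph{hole}. Virtual server $i$ always lies in $[p_{i-1},p_i]$.

It suffices to treat \LDC. It costs no more than \DC, and it coincides with \WFA{} on this space, as we now check. Let $w(i)$ be the optimal cost of ending with hole $i$. A request to $p_i$ changes only $w(i)$, raising it to the minimum of $w(i-1)+d_i$ and $w(i+1)+d_{i+1}$, with undefined terms omitted. So the points
\[
p_i-\tfrac12\bigl(d_i+w(i-1)-w(i)\bigr),\qquad1\le i\le k,
\]
move exactly as the virtual servers. A neighbor of $p_i$ attains this minimum exactly when the virtual server on its side reaches $p_i$.

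Call a request \emph{effective} if it changes the real or virtual state of \LDC. Call a state \emph{$j$-settled} if no request to $p_0,\dots,p_{j-1}$ is effective. Equivalently, virtual servers $1,\dots,j$ are on $p_0,\dots,p_{j-1}$ and the hole is at least $j$.

There is a number $N=N(k,L)$ bounding the number of effective requests in any stretch without requests to $p_k$. Indeed, $w(k)$ is then fixed, and each virtual move increases one of the integers $w(i)$, all of which remain within $p_k-p_0$ of $w(k)$. Between virtual moves, the hole cannot reverse direction, since that would require one virtual server to be on two points.

Suppose first that we always issue the effective request of least index. A \emph{$j$-cycle} starts in a $j$-settled state with hole $j$ in which, if $j<k$, virtual server $j+1$ is farther than $d_j$ from $p_j$. It begins with a request to $p_j$ and lasts until the state is $j$-settled again. Its first request moves real and virtual server $j$ to $p_j$. If $j\ge2$, this is followed by $L-1$ consecutive $(j-1)$-cycles, each pulling virtual server $j$ back by $d_{j-1}$. Before the cycle ends, real server $j$ must return to $p_{j-1}$. So a $j$-cycle costs at least $\chi_j$, where $\chi_1=2d_1$ and $\chi_j=2d_j+(L-1)\chi_{j-1}$. Hence
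\[
\chi_k=2d_k\sum_{i=0}^{k-1}(1-1/L)^i.
\]

Now draw requests independently, with the probability of $p_i$ proportional to $A^{-i}$ for a large $A$. In any state, the next effective request is the one of least index with probability at least $1-1/A$. So a request to $p_k$ finds the state $k$-settled with probability at least $1-N/A$. If it does, it starts a $k$-cycle with probability at least $1-N/A$.

In the long run, \LDC{} therefore pays at least $(1-2N/A)\chi_k$ per request to $p_k$. An offline algorithm pays at most $2d_k$ per such request and nothing for the others. Choose $L$ and then $A$ large enough.
\end{proof}

\section{Direct Comparison and Average Analysis}

A comparison with \OPT{} can hide differences between online algorithms, since it is decided by the worst multiset. The next result applies to each multiset separately.

\begin{theorem}\label{thm:direct}
For every metric space, every multiset $R$, and every online algorithm $\ALGB$, which may be randomized and may know $R$,
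\[
\E[\LEAD]=O_\eps\bigl(\E[\ALGB]+\|S\|\bigr).
\]
In particular, the polynomial-time version satisfies this with an absolute constant.
\end{theorem}
\begin{proof}
Theorem~\ref{thm:lead}, applied to single stations attaining $F_k(R)$, gives $\E[\LEAD]\le O_\eps(F_k(R))+\|S\|$. It remains to bound $F_k(R)$.

Let $m=\lceil T/2\rceil$, and let $Q$ and $Q'$ be the first and the last $m$ requests. They have the same distribution, and together they cover $R$. So
\[
F_\infty(R)\le\E[F_\infty(Q)+F_\infty(Q')]\le2\E[F_k(Q')].
\]
If $T\ge2$, apply Lemma~\ref{lem:sample} with times $m$ and $T$ and parameter $1$, taking $g$ to be the distance to a set attaining $F_k(Q)$. This gives
\[
F_k(R)\le3\E[F_k(Q)]+O(F_\infty(R))=O(\E[F_k(Q')]).
\]
The conclusion is trivial for $T=1$.

We may assume that $\ALGB$ is lazy. Let $X_t\subseteq V$ be its configuration after $t$ requests. Given those requests and the random bits of $\ALGB$, all later positions have the same distribution. Hence, for $0\le t\le T-m$,
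\[
\E[D(X_t,Q')]=m\E[d(r_{t+1},X_t)].
\]
There are at least $m$ such values of $t$, and $\sum_t\E[d(r_{t+1},X_t)]\le\E[\ALGB]$. So for one of them, $\E[D(X_t,Q')]\le\E[\ALGB]$. Also, $\E\|X_t\|\le\|S\|+\E[\ALGB]$. Thus $\E[F_k(Q')]\le2\E[\ALGB]+\|S\|$.
\end{proof}

Average Analysis~\cite{ADLO07} compares mean costs over all sequences of a given length on a finite space. Averaging Theorem~\ref{thm:direct} over multisets shows that \LEAD{} is within a constant factor of every online algorithm under this measure. The same holds for independent requests from any distribution.

\section{The Worst-Case Measures}

The Max/Max Ratio~\cite{BDB94} compares the largest costs over sequences of a given length. Relative Worst Order Analysis~\cite{BF07} compares two algorithms on their respective worst orderings of each multiset. We write $c_{\mathrm u}(\ALG,\ALGB)$ for the infimum of the factors by which the worst-order cost of $\ALGB$ bounds that of $\ALG$, up to an additive constant.

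The guarantees for \LEAD{} can be combined with worst-case guarantees by a standard switching argument (see~\cite{FRR94}). Raghvendra~\cite{R16} obtained simultaneous optimality for adversarial and random order in the related problem of online metric matching.

\begin{corollary}\label{cor:all}
On every metric space, there is one deterministic algorithm $\ALG$ such that:
\begin{enumerate}
\item its Competitive Ratio is $O(k)$, and $c_{\mathrm u}(\ALG,\ALGB)=O(k)$ for every $\ALGB$;
\item its Random Order Ratio is $O(\log(k+1))$;
\item up to an additive $O(\|S\|)$, it is within a constant factor of every online algorithm on each multiset in random order, and hence under Average Analysis;
\item if the space is bounded, its Max/Max Ratio is within a constant factor of that of every deterministic online algorithm.
\end{enumerate}
In general, none of these bounds can be improved by more than a constant factor by a deterministic algorithm.
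\end{corollary}
\begin{proof}
Given two lazy algorithms, follow one until its cost, including the current request, exceeds twice that of the other. Then switch, and continue in the same way. Let $m_t$ be the smaller of the two costs at time $t$. A switch at time $t$ costs at most $3m_t$, and the period it ends costs at most $2m_t$. The value $m_t$ at least doubles between switches. Including the last period, the total is at most $12m_T$.

Use this to combine \LEAD, with the parameters of Proposition~\ref{prop:poly}, and \WFA. On a bounded space, also combine the result with the algorithm that makes round trips from a near-optimal $k$-center solution. That algorithm has property~4~\cite{BDB94}. The bound on $c_{\mathrm u}$ follows from competitiveness.

The lower bounds for the Competitive Ratio and the Random Order Ratio are in~\cite{MMS90} and Proposition~\ref{prop:lower}. For $c_{\mathrm u}$, fix $k+1$ points, and let $\nu_i$ be the distance from point $i$ to the nearest other one. Always request a point that the lazy version of the given algorithm leaves uncovered. If point $i$ is requested $n_i$ times, the cost is at least $\sum_in_i\nu_i$, up to an additive constant. The algorithm $\ALGB_i$ that serves point $i$ by round trips and covers the others pays at most $2n_i\nu_i$ plus a constant, in every order. So $c_{\mathrm u}\ge(k+1)/2$ against some $\ALGB_i$.
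\end{proof}

\section{Concluding Remarks}

For two servers on three points, the Random Order Ratio gave the same values as Competitive Analysis for the algorithms studied in~\cite{BIL15}. For general $k$, the two measures separate. Random order lowers the deterministic ratio from $k$ to $(1+o(1))\ln k$, which is below the randomized adversarial ratio. It also distinguishes \LEAD{} from algorithms that are optimal in the worst case. Still, the five measures of Corollary~\ref{cor:all} can be satisfied together at a constant-factor loss.

Three questions remain. First, we have not removed the additive term $O_\eps(\|S\|)$. Without it, the algorithm would also have to decide well which initial server goes where, a task resembling online metric matching. Second, our polynomial-time algorithm attains the right order but not the leading constant. Third, we have not treated Bijective Analysis, which compares entire cost distributions rather than their means. Its approximate version~\cite{ARS16} is a natural candidate for inclusion in Corollary~\ref{cor:all}.

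\end{document}
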